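\documentclass[a4paper,conference]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[cmex10]{amsmath}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{construction}{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\vec}[1]{\mathbf{#1}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Nonlinear Coding Based on Behrend Sets Outperforms Vector Linear Coding on the Combination Network}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large gaps in alphabet size between different classes of network codes are known for modified combination networks. This paper treats the combination network itself, whose solutions are ordinary error-correcting codes. For every $Q\geq3$ we give combination networks that have a nonlinear solution over $Q$ symbols, while every scalar or vector linear solution needs more than $1.088Q$ symbols. It needs more than $1.188Q$ symbols if $Q$ is large, and at least $Q^{1.088}$ symbols in characteristic two. Conversely, a combination network that is solvable over $Q$ symbols always has a scalar linear solution over a field of characteristic two with fewer than $144Q^4$ elements. The separation rests on a new family of codes of length $r$, fixed distance $d\geq4$ and redundancy $(d-3+o(1))\log_Q r$. For $d=4$ and $d=5$ they meet the Hamming bound asymptotically over every alphabet. We show that nonbinary linear and additive codes miss this bound for every even $d\geq4$. In particular, for $d=4$ nonlinear codes are larger than all linear codes by a positive power of the length.
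\end{abstract}

\begin{IEEEkeywords}
multicast networks, combination network, alphabet size, vector network coding, nonlinear codes, Hamming bound, Behrend sets.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}
In network coding~\cite{ACLY}, a node may send functions of the packets it receives. A choice of functions that lets every receiver recover its messages is a \emph{solution}. In a \emph{scalar linear} solution the packets are field elements and the functions are linear. In a \emph{vector linear} solution~\cite{EF} the packets are vectors and the coefficients are matrices. A general solution may be \emph{nonlinear}. In multicast networks all three classes reach the same rate, so they are compared by the \emph{alphabet size} they require.

Dougherty \emph{et al.}~\cite{DFZ} gave multicast networks with a binary solution but no binary linear solution, and Sun \emph{et al.}~\cite{Sun} separated vector from scalar solutions. Etzion and Wachter-Zeh~\cite{EW16,EW18} then showed that the gap can be superpolynomial: a vector alphabet of size $q^t$ can replace a field of size $q^{\Theta(t^2)}$. Their networks are combination networks with additional links. Liu \emph{et al.}~\cite{Liu} analyzed this family further, and Cai \emph{et al.}~\cite{Cai} found gaps after deleting receivers from the combination network.

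For the unmodified combination network, these methods give no gap. Its solutions are exactly the codes in the Hamming metric~\cite{RA}, so here the question is how much is lost by restricting to linear codes. For minimal combination networks, the scalar field size is the subject of the MDS conjecture; see~\cite{Ball} and the recent work~\cite{Fan,CH}. For the other combination networks, the Nordstrom--Robinson and Preparata codes~\cite{MS} beat linear codes, and so do various additive codes~\cite{Kurz}. To our knowledge, for a fixed alphabet and a fixed distance, all proved advantages are bounded factors in the number of codewords.

This paper shows that the loss is larger. Our main result (Theorem~\ref{thm:gap}) is that for every $Q\geq3$ there are combination networks that are solvable over $Q$ symbols, but in which every vector linear solution needs an alphabet larger by a constant factor. Over fields of characteristic two it needs a polynomially larger alphabet. We also prove that the gap on a combination network is never more than polynomial (Theorem~\ref{thm:poly}). Hence the superpolynomial gaps of~\cite{EW16} cannot occur without modifying the network.

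The separation follows from progress on a classical problem: find the least coefficient $c$ for which $Q$-ary codes of length $r\to\infty$ and fixed distance $d$ can have redundancy $(c+o(1))\log_Qr$. The Hamming bound gives $c\geq\lfloor(d-1)/2\rfloor$, and binary BCH codes attain it. For large alphabets, the best coefficients known to us are close to $3/2$ for $d=4$~\cite{EB}, $7/3$ for $d=5$ and $3$ for $d=6$~\cite{Dumer}, and $d-3+1/(d-2)$ in general, due to Yekhanin and Dumer~\cite{YD}. We obtain $c\leq d-3$ for all $Q$ and all $d\geq4$ (Theorem~\ref{thm:nonlinear}). This determines $c$ for $d=4$ and $d=5$ over every alphabet. For additive codes, which include the linear ones, we prove that $c$ exceeds the Hamming value whenever $Q\geq3$ and $d\geq4$ is even (Theorem~\ref{thm:linear}). For quaternary additive codes with $d=4$ we find its exact value.

Our construction starts from an idea in~\cite{YD}: the locators of a minimum-weight word of a BCH code are rigid, so such words can be removed by restricting the locators. There, the restriction costs $1/(d-2)$ in the coefficient. We work with small integer symbols and a large, specially chosen prime. The restriction can then be made by Behrend's sphere construction~\cite{Behrend}, at no cost in the coefficient. A related combination of a parabola with Behrend sets was used by Ruzsa for hypergraphs of girth five; see~\cite{TV}. Our bound for additive codes uses the polynomial method of Croot, Lev and Pach~\cite{CLP} and Ellenberg and Gijswijt~\cite{EG}. For $d=4$ it is a direct application of their bound, in the form of~\cite{Blasiak}.

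The rest of the paper is arranged as follows. Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:network} describes the network. Section~\ref{sec:nonlinear} constructs the nonlinear solutions. Section~\ref{sec:linear} bounds the linear solutions and derives the gap. Section~\ref{sec:poly} proves the polynomial upper bound, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
\subsection{Codes}
Let $A_Q(r,d)$ be the largest size of a code of length $r$ and Hamming distance at least $d$ over $Q$ symbols. For a prime $p$ and $Q=p^t$, an \emph{additive} code is an $\F_p$-subspace of $(\F_p^t)^r$, with $\F_p^t$ as its alphabet. Let $B_Q(r,d)$ be the largest size of an additive code of distance at least $d$. Linear codes over $\F_Q$ are additive.

We use three standard bounds~\cite{vL}. Consider a $Q$-ary code with $M\geq2$ words, length $r$ and distance at least $d$. The Hamming bound says that, for $2u<d$,
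\begin{equation}\label{eq:hamming}
M\sum_{i=0}^{u}\binom ri(Q-1)^i\leq Q^r .
\end{equation}
The Plotkin bound says that
\begin{equation}\label{eq:plotkin}
d\leq\frac{M}{M-1}\cdot\frac{Q-1}{Q}\cdot r .
\end{equation}
Finally, by the Varshamov bound, a linear code over $\F_q$ of length $r$, dimension $h$ and distance at least $d$ exists if
\begin{equation}\label{eq:varshamov}
\sum_{i=0}^{d-2}\binom{r-1}{i}(q-1)^i<q^{r-h}.
\end{equation}

\subsection{Polynomials and Sum-Free Sets}
Every function $\F_p^n\to\F_p$ is a unique polynomial with degree at most $p-1$ in each variable. For real $D$, let $m(D)$ be the number of such monomials of total degree at most $D$. For $0<x\leq1$,
\begin{equation}\label{eq:count}
m(D)\leq x^{-D}(1+x+\dots+x^{p-1})^n .
\end{equation}
Define
\begin{equation*}
\Gamma_p\triangleq\min_{0<x\leq1}\frac{1+x+\dots+x^{p-1}}{x^{(p-1)/3}},\qquad
\mu_p\triangleq\frac{\log p}{\log\Gamma_p}.
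\end{equation*}
Then $m((p-1)n/3)\leq\Gamma_p^n$. The ratio $J(p)\triangleq\Gamma_p/p$ decreases with $p$ and tends to $0.8414\ldots$~\cite{Blasiak}. We have $\Gamma_2=3\cdot2^{-2/3}$, $J(2)<0.945$, $J(3)<0.9184$ and $\mu_2=1.0889\ldots$\,. In particular, $\mu_p>1$ for all $p$.

\begin{lemma}[\cite{CLP,EG}]\label{lem:clp}
If $f:\F_p^n\to\F_p$ has degree at most $D$, then every matrix of the form $(f(\vec a_i+\vec b_j))_{i,j}$ has rank at most $2m(D/2)$.
\end{lemma}
\begin{IEEEproof}
Each monomial of $f(\vec a+\vec b)$ has degree at most $D/2$ in $\vec a$ or in $\vec b$. Grouping the terms by this factor writes the matrix as a sum of at most $2m(D/2)$ matrices of rank at most one.
\end{IEEEproof}

A \emph{tri-colored sum-free set} is a family of triples $(\vec a_i,\vec b_i,\vec c_i)$ in an abelian group such that $\vec a_i+\vec b_j+\vec c_k=\vec0$ if and only if $i=j=k$. In $\F_2^n$ there are such sets with $\Gamma_2^{n-o(n)}$ triples~\cite{KSS}. Their construction goes back to Coppersmith and Winograd~\cite{CW}.

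\section{The Combination Network}\label{sec:network}
Let $1\leq h\leq s\leq r$. In the network $\cN_{h,r,s}$, a source holds $h$ messages and has one link to each of $r$ middle nodes. For each set of $s$ middle nodes there is a receiver with one link from each of them, and it requests all $h$ messages. Each message is one symbol of the alphabet, and each link carries one symbol. The following correspondence is from~\cite{RA}.

\begin{lemma}\label{lem:equiv}
The network $\cN_{h,r,s}$ has a solution over $Q$ symbols if and only if $A_Q(r,r-s+1)\geq Q^h$. It has a vector linear solution over $\F_q^t$ if and only if there is an $\F_q$-subspace of $(\F_q^t)^r$ with dimension $ht$ and distance at least $r-s+1$.
\end{lemma}
\begin{IEEEproof}
A middle node has one input, so we may assume that it forwards it. A solution is then a map from the $Q^h$ message tuples to words of length $r$. All receivers can decode if and only if no two tuples are mapped to words that agree in $s$ positions. The solution is vector linear when this map is $\F_q$-linear.
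\end{IEEEproof}

Let $q_n(\cN)$, $q_v(\cN)$ and $q_s(\cN)$ be the smallest alphabet sizes of an arbitrary, a vector linear and a scalar linear solution of $\cN$. Clearly $q_n\leq q_v\leq q_s$. We write $q_v^{(2)}$ and $q_s^{(2)}$ when only fields of characteristic two are allowed. A vector solution over a field of characteristic $p$ is also $\F_p$-linear, so it yields an additive code.

\section{Nonlinear Coding in the Combination Network}\label{sec:nonlinear}
\subsection{Considered Network}
Fix $Q\geq2$ and $d\geq4$, and consider $\cN_{h,r,r-d+1}$ for large $r$. Each receiver misses $w\triangleq d-1$ middle nodes. All constants in this section depend only on $Q$ and $d$.

We will use the integers $0,\dots,Q-1$ as symbols, together with power sums modulo a prime $P$ that is not much larger than $r$. After $d-3$ power sums, the locators of an undetected error pattern form an affine copy of one of finitely many configurations. We first choose $P$ so that all these configurations come from real ones. We then choose the locators on a sphere, which has no three collinear points.

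\subsection{Choice of the Prime}
Let $W$ be the finite set of vectors $\vec c\in\Z^w$ with $0<|c_i|<Q$ for all $i$ and $\sum_ic_i=0$. A \emph{shape} over a field is a tuple $(z_1,\dots,z_w)$ of distinct field elements with $z_1=0$ and $z_2=1$, such that for some $\vec c\in W$,
\begin{equation}\label{eq:shape}
\sum_{i=1}^wc_iz_i^j=0,\qquad j=1,\dots,w-2 .
\end{equation}

\begin{lemma}\label{lem:prime}
There are a number field $K\subset\RR$ and a finite set $\Lambda\subset K\setminus\{0,1\}$ with the following property. For every sufficiently large $x$ there are a prime $P$ with $x<P\leq2x$ and an embedding $\sigma:K\to\QQ_P$, such that the coordinate $z_3$ of every shape over $\F_P$ is the residue of $\sigma(\lambda)$ for some $\lambda\in\Lambda$ with $\sigma(\lambda)\in\Z_P$.
\end{lemma}
Here $\QQ_P$ and $\Z_P$ denote the $P$-adic numbers and the $P$-adic integers.
\begin{IEEEproof}
For fixed $\vec c$, the system~\eqref{eq:shape} has $w-2$ equations in the $w-2$ unknowns $z_3,\dots,z_w$. Its Jacobian matrix is $(jc_iz_i^{j-1})$, with determinant
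\begin{equation}\label{eq:jac}
(w-2)!\prod_{i=3}^wc_i\prod_{3\leq i<k\leq w}(z_k-z_i).
\end{equation}
This is nonzero at a shape if the characteristic is zero or exceeds $\max\{w,Q\}$.

Hence, over an algebraically closed field of characteristic zero, each shape is an isolated solution of a polynomial system with integer coefficients. There are therefore finitely many shapes, and their coordinates are algebraic over $\QQ$. Let $F\subset\CC$ be generated by the coordinates of all complex shapes. Galois conjugation permutes the shapes, so $F/\QQ$ is a finite Galois extension. Let $\iota\in\mathrm{Gal}(F/\QQ)$ be complex conjugation and let $K=F\cap\RR$ be its fixed field. Let $\Lambda$ be the set of real numbers that occur as the third coordinate of a complex shape.

By the Chebotarev density theorem~\cite{LO}, the unramified primes whose Frobenius class contains $\iota$ have positive natural density among all primes. So for large $x$ there is such a prime $P$ in $(x,2x]$, and $P>\max\{w,Q\}$. Choose a prime $\mathfrak P$ of $F$ above $P$ whose Frobenius element is $\iota$. Let $\sigma:F\to F_{\mathfrak P}$ be the embedding into the completion. The Galois group of $F_{\mathfrak P}/\QQ_P$ is generated by $\iota$. Thus, for $\xi\in F$,
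\begin{equation}\label{eq:real}
\sigma(\xi)\in\QQ_P\quad\Longleftrightarrow\quad\xi\in K .
\end{equation}

Now take a shape over $\F_P$. By~\eqref{eq:jac} and Hensel's lemma, it lifts to a solution of~\eqref{eq:shape} in $\Z_P$. The coordinates of the lift are distinct, so it is a shape over $\QQ_P$, and its coordinates are algebraic over $\QQ$. Extending $\sigma$ to all algebraic numbers, we see that the lift is the image of a complex shape. The coordinates of that shape lie in $F$, and by~\eqref{eq:real} they lie in $K$. Its third coordinate is the required $\lambda$.
\end{IEEEproof}

\subsection{Choice of the Locators}
The next lemma is Behrend's construction~\cite{Behrend}, carried out in a real number field.

\begin{lemma}\label{lem:behrend}
Let $K\subset\RR$ be a number field and let $\Lambda\subset K\setminus\{0,1\}$ be finite. There is a constant $C_0$ such that the following holds for every $r\geq2$, every prime $P\geq r\exp(C_0\sqrt{\log r})$ and every embedding $\sigma:K\to\QQ_P$. There is a set $A\subset\F_P$ of size $r$ such that no distinct $a_1,a_2,a_3\in A$ satisfy
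\begin{equation}\label{eq:ratio}
a_3-a_1=\bar\lambda\,(a_2-a_1),
\end{equation}
where $\bar\lambda$ is the residue of some $\sigma(\lambda)\in\Z_P$ with $\lambda\in\Lambda$.
\end{lemma}
\begin{IEEEproof}
Let $\cO$ be the ring of integers of $K$, and fix a $\Z$-basis of $\cO$, of size $\kappa$. For $\xi\in\cO$, let $\hgt(\xi)$ be the largest absolute value of its coordinates, and let $\Nm(\xi)$ be its norm. Fix a positive integer $N$ with $N\Lambda\subset\cO$.

For integers $D\geq3$ and $L\geq1$, let $X\subset\cO^D$ consist of the vectors whose entries have all their coordinates in $\{1,\dots,L\}$. Then $|X|=L^{\kappa D}$. Let $Y$ be the set of all vectors
\begin{equation*}
\vec x_2-\vec x_1\quad\text{and}\quad N(\vec x_3-\vec x_1)-N\lambda(\vec x_2-\vec x_1),
\end{equation*}
where $\vec x_1,\vec x_2,\vec x_3\in X$ and $\lambda\in\Lambda$. There is a constant $B\geq1$, independent of $D$ and $L$, such that
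\begin{equation*}
\hgt(\xi\xi')\leq B\hgt(\xi)\hgt(\xi'),\qquad|\Nm(\xi)|\leq(B\hgt(\xi))^\kappa,
\end{equation*}
and every entry of a vector in $Y$ has height at most $BL$. In particular, $|Y|\leq(3BL)^{\kappa D}$.

For $\vec x\in X$, the sum of the squares of its entries has height at most $BDL^2$. It therefore takes at most $(3BDL^2)^\kappa$ values. So it is constant on some $S\subseteq X$ with
\begin{equation*}
|S|\geq\bigl(L^{D-2}/(3BD)\bigr)^\kappa .
\end{equation*}
Since $K\subset\RR$, the set $S$ lies on a sphere in $\RR^D$, and no three of its points are collinear. Choose
\begin{equation*}
D=2+\bigl\lceil\sqrt{\log r}\,\bigr\rceil,\qquad L=\bigl\lceil(3BDr^{1/\kappa})^{1/(D-2)}\bigr\rceil .
\end{equation*}
Then $|S|\geq r$, and
\begin{equation*}
(3B^2L)^{\kappa D}\leq(6B^2)^{\kappa D}(3BD)^{3\kappa}r^{1+2/(D-2)} .
\end{equation*}
For a suitable $C_0$ the right side is less than $r\exp(C_0\sqrt{\log r})$. Hence $P>(3B^2L)^{\kappa D}$.

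The embedding $\sigma$ maps $\cO$ into $\Z_P$, so it induces a ring homomorphism $\pi:\cO\to\F_P$. The kernel of $\pi$ is an ideal of index $P$, so its elements have norm divisible by $P$. A nonzero entry of a vector in $Y$ has nonzero norm of absolute value at most $(B^2L)^\kappa<P$. It is therefore not in the kernel.

Choose $\theta_1,\dots,\theta_D\in\F_P$ independently and uniformly, and put $\phi(\vec x)=\sum_i\theta_i\pi(x_i)$. A nonzero vector of $Y$ is mapped to zero with probability $1/P$. Since $|Y|<P$, we can fix $\phi$ so that it vanishes on no nonzero vector of $Y$. In particular, $\phi$ is injective on $S$. Let $A$ be any $r$-subset of $\phi(S)$.

Suppose that $a_i=\phi(\vec x_i)$ with $\vec x_i\in S$ satisfy~\eqref{eq:ratio}. Since $\pi(N\lambda)=N\bar\lambda$, the map $\phi$ vanishes on $N(\vec x_3-\vec x_1)-N\lambda(\vec x_2-\vec x_1)\in Y$. This vector is then zero. So $\vec x_1,\vec x_2,\vec x_3$ are distinct collinear points of $S$, a contradiction.
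\end{IEEEproof}

\subsection{Nonlinear Solution}
\begin{construction}\label{con:nonlinear}
Take $K$ and $\Lambda$ from Lemma~\ref{lem:prime}, and $C_0$ from Lemma~\ref{lem:behrend}. For large $r$, apply Lemma~\ref{lem:prime} with $x=r\exp(C_0\sqrt{\log r})$ to obtain $P$ and $\sigma$. Let $A=\{a_1,\dots,a_r\}\subset\F_P$ be given by Lemma~\ref{lem:behrend}. The syndrome of $\vec y\in\{0,\dots,Q-1\}^r$ consists of
\begin{equation*}
\sum_{i=1}^ry_i\bmod wQ\quad\text{and}\quad\sum_{i=1}^ry_ia_i^j\in\F_P,\ \ j=1,\dots,d-3 .
\end{equation*}
Let $\cC$ be a largest set of words with a common syndrome.
\end{construction}

\begin{theorem}\label{thm:nonlinear}
The code $\cC$ has distance at least $d$. Consequently, for every $Q\geq2$ and $d\geq4$ there is a constant $C$ such that, for all large $r$,
\begin{equation}\label{eq:nonlinear}
A_Q(r,d)\geq\frac{Q^r}{r^{d-3}\exp(C\sqrt{\log r})} .
\end{equation}
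The network $\cN_{h,r,r-d+1}$ is solvable over $Q$ symbols whenever $Q^h$ is at most the right side.
\end{theorem}
\begin{IEEEproof}
Suppose that two distinct words of $\cC$ differ in at most $w$ positions. Let $\vec c\in\Z^r$ be their difference. The sum $\sum_ic_i$ is divisible by $wQ$ and has absolute value less than $wQ$, so it is zero. Therefore
\begin{equation}\label{eq:moments}
\sum_ic_ia_i^j=0\ \text{ in }\F_P,\qquad j=0,\dots,w-2 .
\end{equation}
As $P>Q$, the nonzero $c_i$ remain nonzero in $\F_P$. If there were at most $w-1$ of them, \eqref{eq:moments} would contradict the invertibility of a Vandermonde matrix. So there are exactly $w$, and we may number their positions $1,\dots,w$.

Put $z_i=(a_i-a_1)/(a_2-a_1)$. Since $z_i^j$ is a polynomial of degree $j$ in $a_i$, the equations~\eqref{eq:moments} show that $(z_1,\dots,z_w)$ is a shape over $\F_P$. By Lemma~\ref{lem:prime}, the elements $a_1,a_2,a_3$ satisfy~\eqref{eq:ratio}. This contradicts the choice of $A$.

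There are at most $wQP^{d-3}$ syndromes, and $P\leq2r\exp(C_0\sqrt{\log r})$. This gives~\eqref{eq:nonlinear}. The last statement follows from Lemma~\ref{lem:equiv}.
\end{IEEEproof}

\subsection{Analysis}
For $d=4$ and $d=5$ we have $d-3=\lfloor(d-1)/2\rfloor$. Comparing~\eqref{eq:nonlinear} with~\eqref{eq:hamming} gives the following.

\begin{corollary}\label{cor:hamming}
For every fixed $Q\geq2$, as $r\to\infty$,
\begin{equation*}
A_Q(r,4)=Q^rr^{-1-o(1)},\qquad A_Q(r,5)=Q^rr^{-2-o(1)} .
\end{equation*}
\end{corollary}

Thus two errors can be corrected over any alphabet with redundancy $(2+o(1))\log_Qr$, and this is optimal. For $d=6$, Theorem~\ref{thm:nonlinear} matches the coefficient of~\cite{Dumer}. For $d\geq7$ it improves that of~\cite{YD}, although BCH codes remain better when $d$ is large compared with $Q$.

\section{Linear Coding in the Combination Network}\label{sec:linear}
\subsection{A Bound for Scalar and Vector Solutions}
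\begin{theorem}\label{thm:linear}
Let $p^t\geq3$ and $u\geq1$. Let $\cC\subseteq(\F_p^t)^r$ be an additive code with codimension $n$ over $\F_p$ and distance at least $2u+2$.
\begin{enumerate}
\item If $u=1$, then $r\leq4\Gamma_p^n$.
\item In general, $\lfloor r/u\rfloor^u\leq2^{u+1}\gamma^n$, where $\gamma<p$ depends only on $p$ and $u$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Let $H:(\F_p^t)^r\to\F_p^n$ be a linear map with kernel $\cC$. Since $p^t\geq3$, there are nonzero symbols $\alpha,\beta$ with $\alpha+\beta\neq0$. For a symbol $\xi$, let $\xi^{(i)}$ be the word with $\xi$ in position $i$ and zeros elsewhere.

Let $k=\lfloor r/u\rfloor$, and assume $k\geq1$. Choose disjoint sets $T_1,\dots,T_u$ of $k$ positions each. For $I=(i_1,\dots,i_u)\in T_1\times\dots\times T_u$ and $l\in T_1$, put
\begin{align*}
\vec a_I&=H\bigl(\alpha^{(i_1)}+\alpha^{(i_2)}+\dots+\alpha^{(i_u)}\bigr),\\
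\vec b_I&=H\bigl(\beta^{(i_1)}-\alpha^{(i_2)}-\dots-\alpha^{(i_u)}\bigr),\\
\vec c_l&=H\bigl((\alpha+\beta)^{(l)}\bigr).
\end{align*}
The $k$ vectors $\vec c_l$ are distinct, as the distance exceeds two. We claim that
\begin{equation}\label{eq:diag}
\vec a_I+\vec b_{I'}=\vec c_l\quad\Longleftrightarrow\quad I=I'\text{ and }l=i_1 .
\end{equation}
Indeed, the left side says that a certain word of weight at most $2u+1$ is in $\cC$. That word must be zero. On $T_j$ with $j\geq2$ this gives $i_j=i_j'$. On $T_1$ it gives $\alpha^{(i_1)}+\beta^{(i_1')}=(\alpha+\beta)^{(l)}$, so $i_1=i_1'=l$. The converse is immediate.

Let $D\geq0$ and suppose that $k\geq2m(D)$. The polynomials of degree less than $(p-1)n-D$ have codimension $m(D)$ among all functions on $\F_p^n$. Those that vanish outside $\{\vec c_l:l\in T_1\}$ thus form a space of dimension at least $k-m(D)\geq k/2$. This space contains a function $f$ that is nonzero on at least $k/2$ points. By~\eqref{eq:diag}, the matrix $(f(\vec a_I+\vec b_{I'}))_{I,I'}$ is diagonal, with at least $k^u/2$ nonzero entries. Applying Lemma~\ref{lem:clp}, we conclude that for every $D\geq0$,
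\begin{equation}\label{eq:either}
k<2m(D)\quad\text{or}\quad k^u\leq4m\Bigl(\frac{(p-1)n-D}{2}\Bigr).
\end{equation}

For $u=1$, take $D=(p-1)n/3$. Both cases give $r\leq4m(D)\leq4\Gamma_p^n$.

For general $u$, choose $x\in(0,1)$ with $1+x+\dots+x^{p-1}\leq p^{1/(4u)}$. Then choose $\delta\in(0,1)$ with $x^{-\delta(p-1)}\leq p^{1/(4u)}$, and take $D=\delta(p-1)n$. By~\eqref{eq:count}, $m(D)\leq p^{n/(2u)}$. By Hoeffding's inequality for a sum of $n$ independent uniform variables on $\{0,\dots,p-1\}$,
\begin{equation*}
m\bigl((1-\delta)(p-1)n/2\bigr)\leq p^n\exp(-\delta^2n/2).
\end{equation*}
The second statement now follows from~\eqref{eq:either} with $\gamma=\max\{\sqrt p,\,p\exp(-\delta^2/2)\}$.
\end{IEEEproof}

An additive code of codimension $n$ has $Q^r/p^n$ words. Together with Corollary~\ref{cor:hamming}, this gives the next statement.

\begin{corollary}\label{cor:separation}
Let $Q=p^t\geq3$ be fixed. For every $u\geq1$ there is an $\varepsilon>0$ with $B_Q(r,2u+2)=O(Q^rr^{-u-\varepsilon})$. Moreover, $B_Q(r,4)\leq Q^r(r/4)^{-\mu_p}$, and hence
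\begin{equation*}
\frac{A_Q(r,4)}{B_Q(r,4)}\geq r^{\mu_p-1-o(1)} .
\end{equation*}
\end{corollary}

The assumption $Q\geq3$ is necessary, as the extended binary BCH codes show.

\subsection{An Optimal Vector Solution}
For packets of two bits, the first part of Theorem~\ref{thm:linear} is asymptotically tight.

\begin{construction}\label{con:vector}
Let $\rho\geq3$, and let $(\vec a_i,\vec b_i,\vec c_i)$, $i=1,\dots,r$, be a tri-colored sum-free set in $\F_2^{2\rho-2}$. Define a linear map $H:(\F_2^2)^r\to\F_2^{2\rho}$ by sending the symbols $(1,0)$, $(0,1)$ and $(1,1)$ in position $i$ to
\begin{equation*}
(\vec a_i,1,0),\qquad(\vec b_i,0,1),\qquad(\vec c_i,1,1),
\end{equation*}
respectively. This is consistent because $\vec a_i+\vec b_i=\vec c_i$. Let $\cC$ be the kernel of $H$.
\end{construction}

\begin{theorem}\label{thm:vector}
As $\rho\to\infty$, the largest $r$ for which $\cN_{r-\rho,r,r-3}$ has a vector linear solution over $\F_2^2$ is $\Gamma_2^{2\rho-o(\rho)}=(3.571\ldots)^{\rho-o(\rho)}$. Also, $B_4(r,4)=4^rr^{-\mu_2+o(1)}$.
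\end{theorem}
\begin{IEEEproof}
The upper bounds follow from Theorem~\ref{thm:linear}. For the lower bounds, consider a word of $\cC$. The last two coordinates of $H$ show that its symbols sum to zero, so its weight is not one.

If its weight is two, its two nonzero symbols are equal. Then $\vec a_i=\vec a_j$ for some $i\neq j$, or the same holds for $\vec b$ or $\vec c$. In the first case $\vec a_i+\vec b_j+\vec c_j=\vec0$, which is excluded, and the other cases are symmetric. If its weight is three, its three nonzero symbols are distinct. Then $\vec a_i+\vec b_j+\vec c_k=\vec0$ with distinct $i,j,k$, which is also excluded.

So $\cC$ has distance at least four, and its dimension is at least $2(r-\rho)$. By~\cite{KSS}, every $r$ up to $\Gamma_2^{2\rho-o(\rho)}$ can be used. Lemma~\ref{lem:equiv} completes the proof.
\end{IEEEproof}

\subsection{Comparison of the Solutions}
For $\cN_{r-\rho,r,r-3}$ over four symbols, nonlinear solutions allow $4^{\rho-o(\rho)}$ middle nodes, and vector solutions allow about $3.57^\rho$. The scalar solutions known to us, which come from caps, allow about $2.6^\rho$ (see~\cite{YD}). We now state the gap in the alphabet size.

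\begin{theorem}\label{thm:gap}
Let $Q\geq3$ be an integer. For every sufficiently large $r$ there is an $h$ such that $\cN=\cN_{h,r,r-3}$ satisfies $q_n(\cN)=Q$, while every vector linear solution with alphabet size $p^t$ satisfies $\Gamma_p^t\geq Q$. Consequently:
\begin{enumerate}
\item $q_s(\cN)\geq q_v(\cN)>1.088\,Q$;
\item $q_v(\cN)>1.188\,Q$ if $Q$ is sufficiently large;
\item $q_v^{(2)}(\cN)\geq Q^{\mu_2}>Q^{1.088}$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Let $h=\lfloor\log_QA_Q(r,4)\rfloor$ and $\rho=r-h$. By Lemma~\ref{lem:equiv}, $\cN$ is solvable over $Q$ symbols. By Corollary~\ref{cor:hamming}, $\rho=(1+o(1))\log_Qr$, so $r^{1/\rho}\to Q$.

A solution over $Q'$ symbols requires $r<(Q')^\rho$, by~\eqref{eq:hamming}. For large $r$ this forces $Q'\geq Q$. Hence $q_n(\cN)=Q$.

A vector linear solution with alphabet size $p^t$ therefore has $p^t\geq3$. It yields an additive code of codimension $t\rho$ and distance at least four. By Theorem~\ref{thm:linear},
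\begin{equation*}
\Gamma_p^t\geq(r/4)^{1/\rho},
\end{equation*}
and the right side tends to $Q$. Since $\Gamma_p>0.84p$, only finitely many pairs $(p,t)$ have $\Gamma_p^t<Q$. All of them are excluded when $r$ is large.

Thus $p^t\geq Q/J(p)^t$. For $p^t\geq3$ we have $J(p)^t\leq\max\{J(3),J(2)^2\}<0.9184$, which gives the first statement. If $Q$ is large, then $p$ or $t$ is large. In both cases $J(p)^t<0.8415$, which gives the second. For $p=2$ we have $2^t=(\Gamma_2^t)^{\mu_2}\geq Q^{\mu_2}$, which gives the third.
\end{IEEEproof}

In terms of packets, the third statement says that a binary vector linear solution needs at least $8.8\%$ more bits per packet than the nonlinear solution.

\section{The Gap Is at Most Polynomial}\label{sec:poly}
The opposite bound holds for all combination networks. It combines the classical bounds with algebraic geometry codes.

We use the following facts about the Garcia--Stichtenoth tower $F_1\subset F_2\subset\cdots$ over $\F_{\ell^2}$~\cite{GS}. The field $F_1$ is rational, and each $F_{i+1}/F_i$ is abelian of degree $\ell$. The genus of $F_i$ is less than $\ell^i$. There are $\ell^2-\ell$ rational places of $F_1$ that split completely in the whole tower.

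\begin{lemma}\label{lem:curves}
Let $\ell$ be a power of two and let $E\geq1$ be an integer. There is a function field over $\F_{\ell^2}$ with genus at most $E-1$ and at least $E(\ell-1)/2$ rational places.
\end{lemma}
\begin{IEEEproof}
If $E\leq\ell$, take the rational function field. Otherwise, let $j\geq0$ be maximal with $2^j\ell\leq E-1$, so that $2^{j+1}\ell\geq E$. Each step of the tower is abelian of degree a power of two. Hence there is a field $F$ with $F_1\subseteq F\subseteq F_i$ for some $i$ and $[F:F_1]=2^j$. It has at least $2^j(\ell^2-\ell)\geq E(\ell-1)/2$ rational places. By the Hurwitz formula,
\begin{equation*}
g(F)-1\leq\frac{g(F_i)-1}{[F_i:F]}<\frac{2^j\ell^i}{\ell^{i-1}}=2^j\ell .
\end{equation*}
So $g(F)\leq2^j\ell\leq E-1$.
\end{IEEEproof}

\begin{theorem}\label{thm:poly}
Every combination network $\cN=\cN_{h,r,s}$ satisfies $q_s^{(2)}(\cN)<144\,q_n(\cN)^4$.
\end{theorem}
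\begin{IEEEproof}
Let $Q=q_n(\cN)\geq2$. Let $\ell$ be the power of two with $6Q^2\leq\ell<12Q^2$, and let $q=\ell^2$. We find a scalar solution over $\F_q$.

Put $d=r-s+1$ and $E=s-h+1$, so that $r-h=d+E-2$. The cases $h=1$ and $d=1$ are trivial, so assume $h,d\geq2$. By Lemma~\ref{lem:equiv} there is a $Q$-ary code $\cC$ with length $r$, size $Q^h$ and distance at least $d$.

Suppose first that $d\leq2E$. Let $u=\lfloor(d-1)/2\rfloor$, so $u\leq E-1$ and $d-2\leq2u$. From~\eqref{eq:hamming} and $Q-1\geq Q/2$ we get
\begin{equation*}
\binom ru\leq2^uQ^{d+E-2-u}\leq2^uQ^{E+u}.
\end{equation*}
Since $u\leq r/2$, it follows that
\begin{equation*}
V\triangleq\sum_{i=0}^u\binom ri\leq(u+1)\binom ru<(2Q)^{2E}.
\end{equation*}
A set of size at most $d-2$ is a union of two sets of size at most $u$. So the left side of~\eqref{eq:varshamov} is at most
\begin{equation*}
V^2q^{d-2}<(2Q)^{4E}q^{d-2}\leq q^{E+d-2}=q^{r-h},
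\end{equation*}
and the required linear code exists.

Now suppose that $d\geq2E+1$. Deleting $d-2E-1$ positions of $\cC$ leaves a code of size $Q^h$, length $r'=s+2E=h+3E-1$ and distance at least $2E+1$. By~\eqref{eq:hamming},
\begin{equation*}
\Bigl(\frac{r'}{E}\Bigr)^E\leq\binom{r'}{E}\leq\frac{Q^{3E-1}}{(Q-1)^E}<(2Q^2)^E .
\end{equation*}
Hence $s<2EQ^2$.

Next, some $Q^2$ words of $\cC$ agree in their first $h-2$ positions. On the other positions they form a code of length $d+E$. By~\eqref{eq:plotkin}, $d\leq(d+E)Q/(Q+1)$, that is, $d\leq QE$. Therefore
\begin{equation*}
r=s+d-1<E(2Q^2+Q)\leq E(\ell-1)/2 .
\end{equation*}

By Lemma~\ref{lem:curves}, there is a function field over $\F_q$ of genus $g\leq E-1$ with distinct rational places $P_0,\dots,P_r$. By the Riemann--Roch theorem, the functions whose only pole is $P_0$, of order at most $h+g-1$, form a space of dimension at least $h$. A nonzero function in this space has at most $h+g-1\leq s-1$ zeros. Evaluating an $h$-dimensional subspace at $P_1,\dots,P_r$ gives a linear code of dimension $h$ and distance at least $r-s+1$.
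\end{IEEEproof}

\section{Concluding Remarks and Future Work}\label{sec:conclusion}
On the combination network, nonlinear solutions can use a smaller alphabet than all scalar and vector linear solutions, and the advantage is at most polynomial. For fields of characteristic two, Theorems~\ref{thm:gap} and~\ref{thm:poly} show that the worst-case linear alphabet size is $Q^{\Theta(1)}$, with an exponent between $1.088$ and $4$. In coding terms, the Hamming bound gives the correct redundancy coefficient for $d=4$ and $d=5$ over every alphabet. For $d=4$ and $Q\geq3$, only codes that are not additive can reach it.

Our lower bounds separate nonlinear from vector linear solutions. They do not separate vector from scalar solutions, for which we prove only the upper bound of Theorem~\ref{thm:poly}. The following problems remain.
\begin{itemize}
\item Decide whether $q_s/q_v$ can stay above a constant greater than one on combination networks with $q_v\to\infty$. Over four symbols, scalar solutions match Theorem~\ref{thm:vector} only if the cap set bound is asymptotically tight over $\F_4$.
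\item Decide whether $q_v/q_n$ is unbounded on combination networks when all characteristics are allowed. Our bound is weakest for large prime fields.
\item Find the best exponent in Theorem~\ref{thm:poly}.
\item Determine the redundancy coefficient of nonbinary codes for $d\geq6$. If $A_Q(r,6)=Q^rr^{-2-o(1)}$, then Theorem~\ref{thm:linear} gives a second family of separations.
\item Decide whether the minimal networks $\cN_{h,r,h}$ have any gap. This is the MDS conjecture for additive and nonlinear codes.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{ACLY} R. Ahlswede, N. Cai, S.-Y. R. Li, and R. W. Yeung, ``Network information flow,'' \emph{IEEE Trans. Inf. Theory}, vol.~46, no.~4, pp.~1204--1216, 2000.

\bibitem{Ball} S. Ball, ``On sets of vectors of a finite vector space in which every subset of basis size is a basis,'' \emph{J. Eur. Math. Soc.}, vol.~14, pp.~733--748, 2012.

\bibitem{Behrend} F. A. Behrend, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Nat. Acad. Sci. USA}, vol.~32, pp.~331--332, 1946.

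\bibitem{Blasiak} J. Blasiak, T. Church, H. Cohn, J. A. Grochow, E. Naslund, W. F. Sawin, and C. Umans, ``On cap sets and the group-theoretic approach to matrix multiplication,'' \emph{Discrete Analysis}, 2017:3.

\bibitem{Cai} H. Cai, J. Chrisnata, T. Etzion, M. Schwartz, and A. Wachter-Zeh, ``Network-coding solutions for minimal combination networks and their sub-networks,'' arXiv:1901.01058.

\bibitem{CH} B. Chen and J. Huang, ``On the MDS conjecture in even characteristic,'' arXiv:2610.28208, 2026.

\bibitem{CW} D. Coppersmith and S. Winograd, ``Matrix multiplication via arithmetic progressions,'' \emph{J. Symbolic Comput.}, vol.~9, pp.~251--280, 1990.

\bibitem{CLP} E. Croot, V. F. Lev, and P. P. Pach, ``Progression-free sets in $\Z_4^n$ are exponentially small,'' \emph{Ann. of Math.}, vol.~185, pp.~331--337, 2017.

\bibitem{DFZ} R. Dougherty, C. Freiling, and K. Zeger, ``Linearity and solvability in multicast networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, no.~10, pp.~2243--2256, 2004.

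\bibitem{Dumer} I. Dumer, ``Nonbinary double-error-correcting codes designed by means of algebraic varieties,'' \emph{IEEE Trans. Inf. Theory}, vol.~41, no.~6, pp.~1657--1666, 1995.

\bibitem{EF} J. B. Ebrahimi and C. Fragouli, ``Algebraic algorithms for vector network coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~2, pp.~996--1007, 2011.

\bibitem{EB} Y. Edel and J. Bierbrauer, ``Recursive constructions for large caps,'' \emph{Bull. Belg. Math. Soc. Simon Stevin}, vol.~6, pp.~249--258, 1999.

\bibitem{EG} J. S. Ellenberg and D. Gijswijt, ``On large subsets of $\F_q^n$ with no three-term arithmetic progression,'' \emph{Ann. of Math.}, vol.~185, pp.~339--343, 2017.

\bibitem{EW16} T. Etzion and A. Wachter-Zeh, ``Vector network coding based on subspace codes outperforms scalar linear network coding,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, Barcelona, 2016.

\bibitem{EW18} T. Etzion and A. Wachter-Zeh, full version of~\cite{EW16}, \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~4, 2018; arXiv:1512.06352.

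\bibitem{Fan} X. Fan, ``A linear-in-$q$ range of dimensions for the MDS conjecture over $\F_q$ in odd characteristic,'' arXiv:2610.03740, 2026.

\bibitem{GS} A. Garcia and H. Stichtenoth, ``On the asymptotic behaviour of some towers of function fields over finite fields,'' \emph{J. Number Theory}, vol.~61, pp.~248--273, 1996.

\bibitem{KSS} R. Kleinberg, W. Sawin, and D. E. Speyer, ``The growth rate of tri-colored sum-free sets,'' \emph{Discrete Analysis}, 2018:12.

\bibitem{Kurz} S. Kurz, ``Additive codes attaining the Griesmer bound,'' preprint, 2024.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, ``Effective versions of the Chebotarev density theorem,'' in \emph{Algebraic Number Fields}. Academic Press, 1977, pp.~409--464.

\bibitem{vL} J. H. van Lint, \emph{Introduction to Coding Theory}, 3rd ed. Springer, 1999.

\bibitem{Liu} H. Liu, H. Wei, S. Puchinger, A. Wachter-Zeh, and M. Schwartz, ``On the gap between scalar and vector solutions of generalized combination networks,'' arXiv:2006.04870.

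\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.

\bibitem{RA} S. Riis and R. Ahlswede, ``Problems in network coding and error correcting codes,'' in \emph{General Theory of Information Transfer and Combinatorics}, LNCS~4123. Springer, 2006.

\bibitem{Sun} Q. T. Sun, X. Yang, K. Long, X. Yin, and Z. Li, ``On vector linear solvability of multicast networks,'' arXiv:1605.02635.

\bibitem{TV} C. Timmons and J. Verstra\"ete, ``A counterexample to sparse removal,'' \emph{European J. Combin.}, vol.~44, pp.~77--86, 2015.

\bibitem{YD} S. Yekhanin and I. Dumer, ``Long nonbinary codes exceeding the Gilbert--Varshamov bound for any fixed distance,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, no.~10, pp.~2357--2362, 2004.
\end{thebibliography}

\end{document}
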